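\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb{E}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\Pa}{\mathcal{P}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\os}{\otimes_{\mathrm{s}}}
\newcommand{\hg}{\hat g}
\newcommand{\hs}{\hat\sigma}
\newcommand{\one}{\mathbf{1}}
\newcommand{\law}{\operatorname{law}}
\begin{document}

\title{An iterative construction of the Gibbs states of the Sherrington--Kirkpatrick model at all temperatures}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

At high temperature, the magnetizations of the Sherrington--Kirkpatrick model solve the TAP equations \cite{TAP}. Bolthausen \cite{Bo} found an iteration which produces a solution and shows how it depends on the couplings. We construct the Gibbs states in this way at every temperature, including the whole phase of broken replica symmetry.

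Let $g$ be a GOE matrix: it is symmetric, and the $g_{ij}$, $i\le j\le N$, are independent centered Gaussians with variance $(1+\delta_{ij})/N$. For $\beta>0$ and $h\geq0$, the Gibbs measure on $\Sigma_N=\{-1,1\}^N$ is
\[
G_g(\sigma)=\frac1{Z(g)}\exp\Big[\frac\beta2\sum_{i,j}g_{ij}\sigma_i\sigma_j+h\sum_i\sigma_i\Big].
\]
The diagonal of $g$ has no influence on it. We write $P_{\beta,h}$ for the joint law of $g$ and a sample $\sigma$ from $G_g$. The TAP equations are
\begin{equation}\label{TAP}
m=\tanh\big(h+\beta gm-\beta^2(1-q)m\big),
\end{equation}
where $q$ is the largest point in the support of the Parisi measure.

The iteration of \cite{Bo} converges up to the de Almeida--Thouless (AT) line, which is now known to be the phase boundary \cite{LoAT}. Chen and Tang \cite{CT} proved that it approximates the magnetizations under an assumption of overlap concentration. It is asked in \cite{Bo} what structure there is beyond the AT line, and two kinds of results are available there. TAP equations have been derived for the states of the model \cite{AJ,CPS}, without a construction of these states. On the other hand, following Subag \cite{Su}, Montanari \cite{Mo} and Sellke \cite{Se} gave incremental iterations which reach the ground state energy, and \cite{Mo} also constructs approximate solutions of (\ref{TAP}). They assume that the Parisi measure has no gap, which Lopatto has since proved \cite{Lo0,Lo}. These results give the correct energy. They leave open whether a true Gibbs sample, or the true ground state, is related to $g$ in the same way as the iterates are.

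We prove that it is. Take a GOE matrix $\hg$, and compute an approximate solution $m$ of (\ref{TAP}) by the scheme of Section \ref{S2}, with a number of steps not depending on $N$. Choose independent spins $\sigma_i$ with means $m_i$, and put
\begin{equation}\label{recipe}
g_{ij}=\hg_{ij}+\frac\beta N(\sigma_i-m_i)(\sigma_j-m_j).
\end{equation}
Then $(g,\sigma)$ can be coupled with a pair having exactly the law $P_{\beta,h}$, such that the spins differ in an arbitrarily small fraction of the sites, and the matrices by an arbitrarily small amount in Hilbert--Schmidt norm. (The norm of $g$ itself is about $\sqrt N$.) Moreover, $m$ is the magnetization of the pure state which contains the Gibbs sample. Seen from a Gibbs sample, the disorder is therefore an explicit matrix of finite rank plus an independent GOE matrix on a subspace of finite codimension. This makes the conditioning method of \cite{Bo,BM} available for the Gibbs measure itself at all temperatures, and for the ground state in zero field.

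With $m=0$, (\ref{recipe}) is the usual planted model \cite{ACO,KZ}, which is valid only when the annealed and the quenched free energies agree. Conditional versions have been used in replica symmetric situations \cite{Bo2,DS,Hu}, and Subag \cite{Su2} described the states of pure spherical models by conditioning on critical points. We know of no earlier description of the law of $(g,\sigma)$ in the low temperature phase of the SK model.

The proof has two parts. Given $\sigma$, the law of $g$ is strongly log-concave. So every symmetric way of choosing $\sigma$ which attains the free energy up to $o(N)$ has nearly the same joint law with $g$. The log-concavity is the familiar one of a posterior in an exponential family with Gaussian prior; only its use here is at issue. The second part is to show that our scheme attains the free energy, entropy included. The scheme combines the conditioning of \cite{Bo}, the increments of \cite{Mo,Se}, and added noise as in the algorithmic stochastic localization of \cite{EMS}. We rely on two theorems from Lopatto's preprint \cite{Lo}, stated as (F2) and (F3) below.

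We do not sample from $G_g$ for a prescribed matrix $g$. For $h=0$ that can be done efficiently if $\beta<1$ (see \cite{DHMR} and the references there), while for $\beta>1$ no stable algorithm can do it \cite{EMS}. So the small change of the matrix should not be expected to be removable.

The following notation is used throughout. For $x,y\in\mathbb R^N$,
\[
\ip xy=\frac1N\sum_ix_iy_i,\quad \|x\|^2=\ip xx,\quad (x\otimes y)_{ij}=\frac{x_iy_j}N,\quad x\os y=x\otimes y+y\otimes x .
\]
Functions act on vectors coordinatewise. For matrices, $|A|^2=\sum_{i,j}A_{ij}^2$. Thus $|x\otimes y|=\|x\|\|y\|$, and the GOE density is proportional to $\exp[-N|g|^2/4]$. $\W$ is the $L^1$-Wasserstein distance between laws of pairs, for the metric
\begin{equation}\label{metric}
|g-g'|+\|\sigma-\sigma'\| .
\end{equation}
Entropy, relative entropy and mutual information are denoted by $H$, $D$ and $I$, and $s(a)$ is the entropy of a spin with mean $a$. The scheme has a parameter $\delta>0$. We write $o(1)$ for a number $a_{N,\delta}$ with $\lim_{\delta\to0}\limsup_{N\to\infty}|a_{N,\delta}|=0$.

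\section{The recursive scheme and the main results}\label{S2}

For the distribution function $x$ of a probability measure $\mu$ on $[0,1]$, let $\Phi$ solve
\[
\partial_t\Phi+\frac{\beta^2}2\big(\Phi''+x(t)\Phi'^2\big)=0,\qquad \Phi(1,y)=\log\cosh y,
\]
where primes are derivatives in $y$, and put
\[
\Pa(x,h)=\log2+\Phi(0,h)-\frac{\beta^2}2\int_0^1tx(t)\,dt .
\]
By the Parisi formula \cite{Gu,Ta}, $N^{-1}\E\log Z$ converges to $\Pa=\min_x\Pa(x,h)$. The minimizer is unique \cite{AC}, and from now on $x,\mu,\Phi$ refer to it. The space derivatives of $\Phi$ are bounded, with $|\Phi'|\le1$ and $0<\Phi''\le1$. For $t\ge q=\max\operatorname{supp}\mu$ we have $x(t)=1$ and $\Phi(t,y)=\log\cosh y+\beta^2(1-t)/2$. We use these expressions also for $t>1$.

With a standard Brownian motion $B$, define
\begin{equation}\label{SDE}
dX_t=\beta^2x(t)\Phi'(t,X_t)\,dt+\beta\,dB_t,\qquad X_0=h,
\end{equation}
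and
\[
M_t=\Phi'(t,X_t),\quad C_t=\beta\Phi''(t,X_t),\quad \psi(t)=EM_t^2,\quad\chi(t)=EC_t .
\]
Up to the AT line, $\psi$ restricted to $[0,q]$ is the function $\psi$ of \cite{Bo}. It\^o's formula gives
\begin{equation}\label{ito}
dM_t=C_t\,dB_t,\qquad \psi'(t)=EC_t^2,\qquad \chi'(t)=-\beta x(t)\psi'(t),
\end{equation}
and $\psi''(t)=\beta^4E\Phi'''(t,X_t)^2$ where $x$ vanishes; see \cite[Lemma 2.1]{Lo}. For $t\geq q$ we have $M_t=\tanh X_t$ and $\chi(t)=\beta(1-\psi(t))$. In this range $X$ is a mixture of two Brownian motions with constant drift. That is, $M_t$ converges to a spin $S\in\{-1,1\}$, and
\begin{equation}\label{filter}
dB_t=d\tilde B_t+\beta(S-M_t)\,dt,\qquad t\ge q,
\end{equation}
where $\tilde B$ is a Brownian motion in the filtration enlarged by $S$. In particular $\psi(\infty)=1$.

We assume $h>0$ unless stated otherwise, and use the following facts.
\begin{enumerate}
\item[(F1)] On $\operatorname{supp}\mu$, one has $\psi(t)=t$ and $\psi'(t)\le1$. See \cite{Ch} or \cite[Lemma 2.2]{Lo}.
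\item[(F2)] $\operatorname{supp}\mu=[q_-,q]$ with $0<q_-\le q<1$ \cite[Theorem 1.1]{Lo}.
\item[(F3)] Let $x$ be constant near some $t>0$. Then $\psi$ is smooth near $t$. If $\psi(t)\le t\psi'(t)$ and $\psi''(t)=0$, then $\psi'''(t)>0$ \cite[Lemma 2.1 and Theorem 2.3]{Lo}.
\end{enumerate}
(F3) is proved in \cite{Lo} for every nondecreasing coefficient with values in $[0,1]$ and every time horizon, so it applies for $t\ge1$ as well.

Fix $0<\delta<\min(\psi(0),1/2)$. Put $t_0=0$, $a_0^2=\psi(0)$, and recursively
\[
d_k=\max(a_k^2,\delta),\qquad t_{k+1}=t_k+d_k,\qquad a_{k+1}^2=\psi(t_{k+1})-\psi(t_k),
\]
with $a_k>0$. Let $n$ be the first index with $t_n\ge q$, and $K$ the first with $t_K\ge1/\delta$. Neither depends on $N$, and $K\le1+\delta^{-2}$.

\begin{lemma}\label{Lpsi}
\begin{enumerate}
\item[a)] $0<\psi'\le1$ on $[0,\infty)$. Moreover $\psi(t)\ge t$ for $t\le q$, and $\psi(t)<t$ for $t>q$.
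\item[b)] $d_k=\delta$ unless $t_{k+1}<q_-$. In particular $q\le t_n<q+\delta$ and $n<K$.
\end{enumerate}
\end{lemma}

\begin{proof}
a) Positivity follows from $\Phi''>0$. On $[q_-,q]$, the bound $\psi'\le1$ is (F1) and (F2), and it extends to $[0,q_-]$, where $\psi$ is convex. For $t\ge q$ we have $\psi'(t)\le\beta^2(1-\psi(t))\to0$. If $\psi'$ exceeded $1$, it would attain its maximum at some $t>q$. At this point
\[
\psi(t)\le q+(t-q)\psi'(t)\le t\psi'(t),\qquad\psi''(t)=0,\qquad\psi'''(t)\le0,
\]
contradicting (F3). Also by (F3), $\psi(t)=t$ cannot hold on an interval to the right of $q$. The remaining claims follow from $\psi(q)=q$.

b) By a), $a_k^2\le d_{k-1}$. So $d_k>\delta$ implies $d_j=a_j^2$ for all $j\le k$, and hence $t_{j+1}=\psi(t_j)$ for these $j$. As $\psi$ is strictly increasing and $\psi(q_-)=q_-$, all these times are less than $q_-$.
\end{proof}

The scheme runs on a GOE matrix $\hg$, with $N>K$. Every site $i$ carries a copy $(B^i,X^i,M^i)$ of (\ref{SDE}), whose driving path is built step by step. We write $m^{(k)}=(M^i_{t_k})_{i\le N}$, so that $m^{(0)}=M_0\one$. Step $k$, for $0\le k<K$, is as follows.
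\begin{enumerate}
\item Let $\phi^{(k)}$ be the unit vector obtained from $m^{(k)}$ by Gram--Schmidt orthogonalization against $\phi^{(0)},\dots,\phi^{(k-1)}$. In case of linear dependence, make any measurable choice of a unit vector orthogonal to these. Let $\Pi_k$ be the projection onto the span of $\phi^{(0)},\dots,\phi^{(k)}$, and $\Pi_k^\perp=\mathrm{Id}-\Pi_k$.
\item With new independent standard Gaussian vectors $\eta^{(k)},\zeta^{(k)}$, put
\begin{align}
\xi^{(k)}&=\Pi_k^\perp\hg\phi^{(k)}+\Pi_k\eta^{(k)},\nonumber\\
B^i_{t_{k+1}}-B^i_{t_k}&=a_k\xi_i^{(k)}+\sqrt{d_k-a_k^2}\;\zeta_i^{(k)}.\label{incr}
\end{align}
\item Interpolate the $B^i$ on $[t_k,t_{k+1}]$ by new independent Brownian bridges, and solve (\ref{SDE}) at each site. This gives $m^{(k+1)}$.
\end{enumerate}
At the end, choose independent spins $\hs_i$ with means $m_i^{(K)}$. We abbreviate $m=m^{(n)}$ and $\Pi=\Pi_{n-1}$.

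The matrix is used only in $K$ multiplications with a vector. The projection $\Pi_k^\perp$ takes the place of the Onsager term. The term $\Pi_k\eta^{(k)}$ has norm of order $N^{-1/2}$, and is there to make $\xi^{(k)}$ exactly Gaussian. Let $\omega^{(k)}$ consist of $\zeta^{(k)}$ and the bridges of step $k$, and let $\G_k$ be generated by the $\xi^{(j)},\omega^{(j)}$ with $j<k$. Our main result is

\begin{theorem}\label{T1}
Let $\beta,h>0$. On one probability space, there exist a pair $(g,\sigma)$ with law $P_{\beta,h}$, a run of the scheme, and a GOE matrix $\tilde g$ independent of $(\G_n,\hs)$, with the following properties.
\begin{enumerate}
\item[a)] $\E|g-\hg|+\E\|\sigma-\hs\|=o(1)$.
\item[b)] $\displaystyle \E\,\Big|\,g-\Pi^\perp\tilde g\,\Pi^\perp-\sum_{k<n}\xi^{(k)}\os\phi^{(k)}-\beta(\hs-m)\otimes(\hs-m)\Big|=o(1)$.
\item[c)] $\E\big\|m-\tanh\big(h+\beta gm-\beta^2(1-q)m\big)\big\|=o(1)$.
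\end{enumerate}
\end{theorem}

\begin{remark}
By Lemma \ref{Ldec} below, the variables $(B^i,(\xi_i^{(k)})_k,\hs_i)$ are i.i.d.\ over the sites, so the description in b) is explicit. The same lemma shows that $\Pi^\perp\tilde g\,\Pi^\perp+\sum_{k<n}\xi^{(k)}\os\phi^{(k)}$ is, up to an error of order $N^{-1/2}$, a GOE matrix on which the first $n$ steps have been run. Given $\G_n$, the $\hs_i$ are independent with means $m_i$, and independent of $\tilde g$. So the pair (\ref{recipe}) has $\W$-distance $o(1)$ from $P_{\beta,h}$.
\end{remark}

A pure state is selected by a weak field in the direction of the sample. For $0<\theta\le1$ and an independent standard Gaussian vector $z$, put
\[
y=\theta\sigma+\sqrt\theta\,z,\qquad G_g^y(\tau)\propto G_g(\tau)\,e^{N\ip y\tau},\qquad m^\theta=\sum_\tau\tau\,G_g^y(\tau).
\]
Then $G_g^y$ is the conditional law of $\sigma$ given $(g,y)$. In particular, $G_g$ is a mixture of these measures.

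\begin{theorem}\label{T2}
In the coupling of Theorem \ref{T1},
\[
\lim_{\theta\to0}\,\limsup_{\delta\to0}\,\limsup_{N\to\infty}\ \E\|m^\theta-m\|^2=0 .
\]
The states $G_g^y$ are pure: two independent samples $\tau,\tau'$ from $G_g^y$ satisfy
\[
\lim_{\theta\to0}\limsup_{N\to\infty}\E|\ip\tau{\tau'}-q|=0.
\]
\end{theorem}

So the scheme computes the magnetizations of the pure states. It also computes Gibbs averages.

\begin{corollary}\label{Cor}
Let $\beta,h>0$, and let $(g,\sigma)$ have law $P_{\beta,h}$.
\begin{enumerate}
\item[a)] For $\varepsilon>0$ there is $c>0$ such that the following holds if $\delta$ is small and then $N$ is large. Every function $f$ which is $1$-Lipschitz for (\ref{metric}) and invariant under permutations of the sites satisfies
\[
\mathbb P\big(|f(g,\sigma)-\E f(\hg,\hs)|\ge\varepsilon\big)\le e^{-cN}.
\]
\item[b)] Let $v^0=\sigma$ and $v^{l+1}=F_l(v^0,\dots,v^l,gv^0,\dots,gv^l)$, with fixed Lipschitz functions $F_l$. For each $l$, the empirical distribution of $(v_i^0,\dots,v_i^l)_{i\le N}$ converges in probability, in the quadratic Wasserstein distance, to a nonrandom law. This law is the limit as $\delta\to0$ of the state evolution for the same iteration started from $(\hg,\hs)$.
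\end{enumerate}
\end{corollary}

Zero field and zero temperature are limiting cases. Let $A_\varepsilon(g)$ be the set of $\sigma\in\Sigma_N$ for which $\ip\sigma{g\sigma}/2$ is within $\varepsilon$ of its maximum. Let $P_\infty$ be the law of $(g,\sigma)$, with $\sigma$ chosen uniformly from the set $A_0(g)$ of ground states.

\begin{theorem}\label{T3}
\begin{enumerate}
\item[a)] For every $\beta>0$,
\[
\lim_{h\to0}\limsup_{N\to\infty}\W(P_{\beta,h},P_{\beta,0})=0,\qquad\limsup_{N\to\infty}\W(P_{\beta,0},P_\infty)\le2\beta^{-1/4}.
\]
Hence Theorem \ref{T1} a), b) describe $P_{\beta,0}$ and $P_\infty$ to any accuracy, if the scheme is run with small $h$ and, for $P_\infty$, with large $\beta$.
\item[b)] All near ground states look alike. If $f(g,\sigma)=F((\sigma_i\sigma_jg_{ij})_{i,j})$, where $F=F_N$ is $1$-Lipschitz for $|\cdot|$, then for $\varepsilon>0$
\[
\limsup_{N\to\infty}\E\Big[\max_{A_\varepsilon(g)}f(g,\cdot)-\min_{A_\varepsilon(g)}f(g,\cdot)\Big]\le6\varepsilon^{1/6}.
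\]
\end{enumerate}
\end{theorem}

Everything rests on two propositions. If $Q$ is a law of $(g,\sigma)$ under which $g$ is a GOE matrix, we put
\[
\Delta(Q)=\frac1ND(Q\|P_{\beta,h})=\frac1N\E\log Z-\E_Q\Big[\frac\beta2\ip\sigma{g\sigma}+h\ip\sigma\one\Big]-\frac1NH_Q(\sigma|g).
\]
This is the amount by which $Q$ misses the free energy.

\begin{proposition}\label{Prig}
Let $h\ge0$, and let $Q=Q_N$ be laws under which $g$ is a GOE matrix and $\sigma$ is exchangeable. With $\Delta=\limsup_N\Delta(Q_N)$,
\[
\limsup_{N\to\infty}\W(Q,P_{\beta,h})\le2\Delta^{1/2}+(1+2\beta)(8\Delta)^{1/4}.
\]
If $\sigma$ has the same law under $Q$ and $P_{\beta,h}$, there is a coupling with equal spins and $\E|g-g'|\le2\Delta(Q)^{1/2}$.
\end{proposition}

\begin{proposition}\label{Pent}
The scheme satisfies $\E D\big(\law(\hs|\hg,\G_n)\,\|\,G_{\hg}\big)=N\,o(1)$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{T1} a) from the propositions]
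Let $Q$ be the law of $(\hg,\hs)$. By Proposition \ref{Pent} and the convexity of relative entropy, $\Delta(Q)=o(1)$. The $\hs_i$ are i.i.d.\ by Lemma \ref{Ldec}, so Proposition \ref{Prig} gives the coupling. The other variables of the run are attached through their conditional law given $(\hg,\hs)$.
\end{proof}

\section{The law of the interaction variables given the spins}

In this section $h\ge0$. Let $P^\sigma$ be the conditional law of $g$ given $\sigma$ under $P_{\beta,h}$. Its density is proportional to
\[
\exp\Big[-\frac N4|g|^2+\frac{N\beta}2\ip\sigma{g\sigma}-\log Z(g)\Big].
\]
Since $\log Z$ is convex, the Hessian of the exponent is at most $-\kappa$, where $\kappa=N/2$. By the Bakry--\'Emery criterion and the Otto--Villani theorem \cite{OV}, every law $\nu$ satisfies
\begin{equation}\label{T2ineq}
W_2(\nu,P^\sigma)^2\le\frac2\kappa D(\nu\|P^\sigma)\le\frac1{\kappa^2}\int\Big|\nabla\log\frac{d\nu}{dP^\sigma}\Big|^2d\nu .
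\end{equation}
Here $W_2$ is the quadratic Wasserstein distance for $|\cdot|$. Also, a $1$-Lipschitz function deviates from its $P^\sigma$-mean by more than $t$ with probability at most $2e^{-\kappa t^2/2}$. For $\nu=P^{\sigma'}$, the gradient in (\ref{T2ineq}) is the constant matrix $\kappa\beta(\sigma'\otimes\sigma'-\sigma\otimes\sigma)$. Therefore
\begin{equation}\label{lip}
W_2(P^{\sigma'},P^\sigma)\le2\beta\|\sigma-\sigma'\| .
\end{equation}

It remains to compare the laws of the spins. Let $M_0=\Phi'(0,h)$, and write $Z_h$ to show the dependence on the field. The Parisi formula and $\Phi''\le1$ give, for real $u$,
\begin{equation}\label{field}
\lim_{N\to\infty}\frac1N\E\log\frac{Z_{h+u}}{Z_h}\le\Pa(x,h+u)-\Pa(x,h)\le uM_0+\frac{u^2}2 .
\end{equation}
By Gaussian concentration, $N^{-1}\log Z_h$ deviates from its mean by more than $t$ with probability at most $2\exp[-Nt^2/\beta^2]$.

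\begin{proof}[Proof of Proposition \ref{Prig}]
Let $Q^\sigma$ be the conditional law of $g$ under $Q$. By the chain rule, $\E_QD(Q^\sigma\|P^\sigma)\le N\Delta(Q)$. So by (\ref{T2ineq}) we can pass from $(g,\sigma)$ to $(g',\sigma)$, where $g'$ has conditional law $P^\sigma$ and $\E|g-g'|^2\le4\Delta(Q)$. This proves the last claim.

For $u>0$, the entropy inequality, applied conditionally on $g$, gives
\[
u\,\E_Q|\ip\sigma\one-M_0|\le\Delta(Q)+\frac1N\E\log\sum_\pm e^{\mp NuM_0}\frac{Z_{h\pm u}}{Z_h}.
\]
By (\ref{field}) and concentration, the limit superior of the right side is at most $\Delta+u^2/2$. Optimizing over $u$, we get
\[
\limsup_N\E_Q|\ip\sigma\one-M_0|\le\sqrt{2\Delta}.
\]
The same holds for $P_{\beta,h}$ with $\Delta=0$.

Two exchangeable spin vectors can be coupled so that their sets of plus spins are nested. Then $\|\sigma-\sigma'\|^2=2|\ip\sigma\one-\ip{\sigma'}\one|$. Hence we can couple $\sigma$ with a vector $\sigma'$ having the spin law of $P_{\beta,h}$, such that $\limsup_N\E\|\sigma-\sigma'\|\le(8\Delta)^{1/4}$. Finally, use (\ref{lip}) to replace $g'$ by a matrix with conditional law $P^{\sigma'}$.
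\end{proof}

\section{Decomposition of the interaction matrix}

Put $\hg^{(0)}=\hg$ and $\hg^{(k)}=\Pi_{k-1}^\perp\hg\,\Pi_{k-1}^\perp$. The next lemma is the conditioning argument of \cite{Bo}, in a form which is exact for finite $N$. In this section, $O(\cdot)$ may depend on $\delta$.

\begin{lemma}\label{Ldec}
\begin{enumerate}
\item[a)] Given $\G_k$, the matrix $\hg^{(k)}$ is distributed as $\Pi_{k-1}^\perp\tilde g\,\Pi_{k-1}^\perp$, with an independent GOE matrix $\tilde g$. For $k<K$, the vector $\xi^{(k)}$ is standard Gaussian and independent of $\G_k$.
\item[b)] For $0\le j\le k\le K$,
\[
\hg^{(j)}=\hg^{(k)}+\sum_{l=j}^{k-1}\xi^{(l)}\os\phi^{(l)}+r,\qquad\E|r|^2=O(1/N).
\]
\item[c)] The variables $(B^i,(\xi_i^{(k)})_k,\hs_i)$, $i\le N$, are i.i.d., and $(B^i,\hs_i)$ is distributed as $((B_t)_{t\le t_K},S)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Assume the first statement of a) for $k$; it is trivial for $k=0$. The vector $\phi=\phi^{(k)}$ is a $\G_k$-measurable unit vector in the range of $\Pi_{k-1}^\perp$, and
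\[
\hg^{(k)}=\hg^{(k+1)}+(\Pi_k^\perp\hg\phi)\os\phi+\ip\phi{\hg\phi}\,\phi\otimes\phi .
\]
By rotation invariance, the three summands are independent given $\G_k$. The first is a GOE matrix compressed by $\Pi_k^\perp$. The vector $\Pi_k^\perp\hg\phi$ is standard Gaussian in the range of $\Pi_k^\perp$, and $\ip\phi{\hg\phi}$ is centered with variance $2/N$. So $\xi^{(k)}$ is standard Gaussian and independent of $\hg^{(k+1)}$, given $\G_k$. As $\omega^{(k)}$ is new, this proves a). Part b) follows since $\E\|\Pi_k\eta^{(k)}\|^2=(k+1)/N$.

By a), all the $\xi_i^{(k)}$, the $\zeta_i^{(k)}$ and the bridges are independent. The increment (\ref{incr}) has variance $d_k$, so the $B^i$ are independent Brownian motions. This gives c), because $E[S|B_t,\,t\le t_K]=M_{t_K}$.
\end{proof}

We compute the inner products from the variables of one site. Write $\xi_k$ for a coordinate of $\xi^{(k)}$, and put
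\[
\varphi_0=\frac{M_0}{a_0},\qquad\varphi_k=\frac{M_{t_k}-M_{t_{k-1}}}{a_k},\qquad\chi_k=\frac1{d_k}\int_{t_k}^{t_{k+1}}\chi(t)\,dt .
\]
The $\varphi_k$ are bounded and orthonormal. By the law of large numbers, the $\|\cdot\|$-distance between $\phi^{(k)}$ and the vector of the $N$ copies of $\varphi_k$ tends to $0$ in all $L^p$, $p<\infty$. So the inner products between the vectors $\phi^{(k)},\xi^{(k)},m^{(k)},\hs$ converge in $L^p$ to the corresponding expectations.

By (\ref{incr}), $\xi_k$ equals $(a_k/d_k)(B_{t_{k+1}}-B_{t_k})$ plus a centered Gaussian independent of $B$ and $S$. Since $S=M_0+\int_0^\infty C\,dB$, we obtain
\begin{equation}\label{inner}
ES\varphi_k=a_k,\qquad ES\xi_k=a_k\chi_k .
\end{equation}
With $M_{t_n}$ in place of $S$, the first value is unchanged for $k\le n$ and the second for $k<n$. For larger $k$ they are $0$.

The function $\chi$ is constant on $[0,q_-]$ and $\beta$-Lipschitz. By Lemma \ref{Lpsi} b), $\chi_0=\chi(0)$ and
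\begin{equation}\label{chik}
|\chi_k-\chi(t)|\le2\beta\delta\qquad\text{for }k\geq1,\ t\in[t_{k-1},t_k].
\end{equation}

\section{Proof of Proposition \ref{Pent}}

We compute the energy of $\hs$, bound its entropy, and compare the sum with $\Pa$. Put $J=\int_0^qtx(t)\,dt$.

\begin{lemma}\label{Len}
$\frac12\E\ip\hs{\hg\hs}=e+o(1)$, where $e=\beta J+\beta(1-q^2)/2$.
\end{lemma}

\begin{proof}
Given $(\G_K,\hs)$, the matrix $\hg^{(K)}$ is centered. By Lemma \ref{Ldec} b) and (\ref{inner}), the left side converges to $\sum_{k<K}a_k^2\chi_k$ as $N\to\infty$. By (\ref{chik}), this sum converges as $\delta\to0$ to
\[
\psi(0)\chi(0)+\int_0^\infty\chi\,d\psi=-\int_0^\infty\psi\,d\chi=\beta\int_0^\infty x\psi\,d\psi .
\]
As $x=0$ before $q_-$, $\psi(t)=t$ on $[q_-,q]$, and $x=1$ after $q$, this equals $e$.
\end{proof}

\begin{lemma}\label{Linfo}
$\displaystyle \frac1NI(\hs;\hg\,|\,\G_n)\le\frac{\beta^2}4(1-q)^2+o(1)$.
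\end{lemma}

\begin{proof}
Let $I_k=I(\hs;\hg|\G_k)$, so that $I_K=0$. The variable $\omega^{(k)}$ is independent of $(\hg,\G_k,\xi^{(k)})$. Therefore
\[
I(\hs;\hg\,|\,\G_k,\xi^{(k)})\le I(\hs,\omega^{(k)};\hg\,|\,\G_k,\xi^{(k)})=I_{k+1},
\]
and the chain rule gives
\begin{equation}\label{chain}
I_k\le I(\hs;\xi^{(k)}|\G_k)+I_{k+1}.
\end{equation}
By Lemma \ref{Ldec} c), the first term on the right is $N$ times the same quantity for one site. This is the mean relative entropy of the law of $\xi_k$, given $S$ and the past up to $t_k$, with respect to the standard Gaussian.

Let $k\ge n$ and $\rho=a_k^2/d_k$. With an independent Brownian motion $B'$, we can realize $\sqrt{d_k}\,\xi_k$ as the increment of $\sqrt\rho\,B+\sqrt{1-\rho}\,B'$ over $[t_k,t_{k+1}]$. By (\ref{filter}), in the filtration enlarged by $S$ this process is a Brownian motion plus the drift $\beta\sqrt\rho\,(S-M_t)$. The relative entropy of such a process with respect to Wiener measure is at most half the expected integral of the squared drift \cite[Proposition 1]{Le}. Hence
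\[
\frac1NI(\hs;\xi^{(k)}|\G_k)\le\frac{\beta^2\rho}2\int_{t_k}^{t_{k+1}}(1-\psi(t))\,dt\le\frac{\beta^2}2a_k^2\,(1-\psi(t_k)).
\]
Summing (\ref{chain}) over $n\le k<K$, we get
\[
\frac{I_n}N\le\frac{\beta^2}2\int_{t_{n-1}}^\infty(1-\psi)\,d\psi=\frac{\beta^2}4\big(1-\psi(t_{n-1})\big)^2 .
\]
Finally, $\psi(t_{n-1})\to q$ as $\delta\to0$.
\end{proof}

\begin{lemma}\label{Lid}
$\displaystyle\Pa=\beta e+hM_0+Es(M_q)-\frac{\beta^2}4(1-q)^2$.
\end{lemma}

\begin{proof}
On $[0,q]$ we have $x\psi=xt$ and $\chi'=-\beta x$. It\^o's formula gives
\[
E\Phi(q,X_q)=\Phi(0,h)+\beta^2J/2 .
\]
Integration by parts gives $\int_0^q\chi\,dt=\beta q(1-q)+\beta J$. So by (\ref{SDE}) and (\ref{ito}),
\[
EX_qM_q=hM_0+\beta^2J+\beta\int_0^q\chi\,dt=hM_0+2\beta^2J+\beta^2q(1-q).
\]
Now $\log2+\Phi(q,X_q)=X_qM_q+s(M_q)+\beta^2(1-q)/2$, and $\int_0^1tx\,dt=J+(1-q^2)/2$. Inserting all this into the definition of $\Pa$ gives
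\[
\Pa=hM_0+Es(M_q)+\beta^2J+\frac{\beta^2}4(1-q)(1+3q),
\]
which is the claim.
\end{proof}

\begin{proof}[Proof of Proposition \ref{Pent}]
The expected relative entropy, divided by $N$, equals
\[
\frac1N\E\log Z-\frac\beta2\E\ip\hs{\hg\hs}-hM_0-\frac1NH(\hs|\hg,\G_n).
\]
Moreover $H(\hs|\hg,\G_n)=N\,Es(M_{t_n})-I(\hs;\hg|\G_n)$. By the Parisi formula and the three lemmas, the displayed quantity is at most $o(1)$. It is also nonnegative.
\end{proof}

\section{Proofs of the theorems}

\begin{proof}[Proof of Theorem \ref{T1} b)]
Let $\gamma$ be the conditional law of $\hg^{(n)}$ given $\G_n$, which is Gaussian by Lemma \ref{Ldec}. Let $\nu$ be its conditional law given $(\G_n,\hs)$. Put $u=\Pi^\perp(\hs-m)$, and let $\gamma^u$ be $\gamma$ shifted by $\beta u\otimes u$. Then
\begin{equation}\label{shift}
\frac1N\E D(\nu\|\gamma^u)=\frac1N\E D(\nu\|\gamma)-\frac\beta2\E\ip u{\hg^{(n)}u}+\frac{\beta^2}4\E\|u\|^4 .
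\end{equation}
The first term on the right is $N^{-1}I(\hs;\hg^{(n)}|\G_n)$. By Lemma \ref{Linfo}, it is at most $\beta^2(1-q)^2/4+o(1)$.

As $S-M_{t_n}$ is orthogonal to $\varphi_0,\dots,\varphi_n$, we have $\|u-(\hs-m)\|\to0$ in all $L^p$. Hence $\E\|u\|^4=(1-q)^2+o(1)$. Using Lemma \ref{Ldec} b), (\ref{inner}) and (\ref{chik}) as in Lemma \ref{Len},
\[
\E\ip u{\hg^{(n)}u}=2\sum_{n<k<K}a_k^2\chi_k+o(1)=2\int_q^\infty\beta(1-\psi)\,d\psi+o(1)=\beta(1-q)^2+o(1).
\]
So (\ref{shift}) is $o(1)$.

The first inequality in (\ref{T2ineq}) also holds for the Gaussian measure $\gamma^u$. Applied conditionally on $(\G_n,\hs)$, it yields a matrix $g^*$ with conditional law $\gamma$ such that
\[
\E|\hg^{(n)}-g^*-\beta u\otimes u|^2=o(1).
\]
Adding independent Gaussian entries in the remaining directions, we can write $g^*=\Pi^\perp\tilde g\,\Pi^\perp$, where $\tilde g$ is a GOE matrix independent of $(\G_n,\hs)$. The claim follows from Lemma \ref{Ldec} b) and part a).
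\end{proof}

\begin{proof}[Proof of Theorem \ref{T1} c)]
By a), we may replace $g$ by $\hg$. The operator norm of $\hg$ is bounded in $L^2$, and $\|\Pi^\perp m\|\to a_n\le\sqrt\delta$. So $\E\|\hg^{(n)}m\|=o(1)$. By Lemma \ref{Ldec} b) and (\ref{inner}), $\hg m$ is therefore, up to $o(1)$, the vector of the $N$ copies of
\[
\sum_{k<n}a_k\xi_k+\sum_{k<n}\chi_ka_k\varphi_k .
\]
The first sum differs from $B_{t_n}$ by a centered Gaussian with variance $t_n-\psi(t_{n-1})\le\delta$. By (\ref{chik}), the second converges in $L^2$, as $\delta\to0$, to
\[
\chi(0)M_0+\int_0^q\chi\,dM=\beta(1-q)M_q+\beta\int_0^qxM_t\,dt .
\]
So $h+\beta\hg m-\beta^2(1-q)m$ is, up to $o(1)$, the vector $(X_q^i)_i$. This proves c), as $M_q=\tanh X_q$ and $E(M_{t_n}-M_q)^2\le\delta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
Fix $\theta$, and put $q_\theta=\E\|m^\theta\|^2=\E\ip{m^\theta}\sigma$. Since $\E\|m\|^2=q+o(1)$,
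\begin{equation}\label{split}
\E\|m^\theta-m\|^2=q-q_\theta+2\E\ip{m^\theta}{\sigma-m}+o(1).
\end{equation}

We first show $q_\theta\ge q-o(1)$. Let
\[
F(g,\sigma)=\frac1NE_z\log\sum_\tau G_g(\tau)\exp\big[N\ip{\theta\sigma+\sqrt\theta z}\tau\big].
\]
This function is $(\beta+1)$-Lipschitz for (\ref{metric}), so $\E F(g,\sigma)=\E F(\hg,\hs)+o(1)$. By Bayes' formula, $N^{-1}I(\sigma;y|g)=\theta-\E F(g,\sigma)$.

Put $\hat y=\theta\hs+\sqrt\theta z$. Apply the Gibbs variational principle with the trial measure $\law(\hs|\hg,\G_n,\hat y)$. With Proposition \ref{Pent}, this gives
\[
\E F(\hg,\hs)\ge\theta-\frac1NI(\hs;\hat y|\hg,\G_n)-o(1)\ge\theta-\frac\theta2\E\|\hs-m\|^2-o(1).
\]
The last step is the bound on the information in a Gaussian channel by the power of the signal. Thus $N^{-1}I(\sigma;y|g)\le\theta(1-q)/2+o(1)$. On the other hand, $q_\theta$ is nondecreasing in $\theta$, and by the I-MMSE relation \cite{GSV},
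\[
\frac1NI(\sigma;y|g)=\frac12\int_0^\theta(1-q_{\theta'})\,d\theta'\ge\frac\theta2(1-q_\theta).
\]
So $q_\theta\ge q-o(1)$.

For the remaining term in (\ref{split}), let $\tau$ have law $G_g^y$, conditionally on all the other variables. The logarithm of $G_g^y/G_{\hg}$ is bounded by $N(2\|y\|+\beta|g-\hg|)$. Therefore
\[
I(\hs;\tau|\hg,\G_n)\le\E D(G_g^y\|G_{\hg})\le N(4\sqrt\theta+o(1)).
\]
By Proposition \ref{Pent}, the measure $\nu=\law(\hs|\hg,\G_n,\tau)$ satisfies $\E D(\nu\|G_{\hg})\le N(4\sqrt\theta+o(1))$. Let $b$ be its barycenter. Then $\|b\|^2$ is the mean overlap of two samples from $\nu$, so Lemma \ref{Lapp} b) gives, for every $\varepsilon>0$,
\[
\E\|b\|^2\le q+\varepsilon+8\sqrt\theta/c(\varepsilon)+o(1).
\]
As $\E[b|\G_n]=m$, we have $\E\|b-m\|^2=\E\|b\|^2-\E\|m\|^2$. Consequently
\[
\E\ip{m^\theta}{\sigma-m}=\E\ip\tau{\hs-m}+o(1)=\E\ip\tau{b-m}+o(1)\le\big(\varepsilon+8\sqrt\theta/c(\varepsilon)\big)^{1/2}+o(1).
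\]
Letting $\theta\to0$ and then $\varepsilon\to0$ in (\ref{split}) proves the first claim.

For the second, note that $\E D(G_g^y\|G_g)=I(\sigma;y|g)\le N\theta/2$. By Lemma \ref{Lapp} b), the overlap $\ip\tau{\tau'}$ exceeds $q+\varepsilon$ with limiting probability at most $\theta/c(\varepsilon)$. Its mean is $q_\theta\ge q-o(1)$, and the claim follows.
\end{proof}

\begin{proof}[Proof of Corollary \ref{Cor}]
a) Given $\sigma$, the variable $f(g,\sigma)$ is exponentially concentrated around $\bar f(\sigma)=\int f(g,\sigma)\,P^\sigma(dg)$. By symmetry, $\bar f$ depends only on $\ip\sigma\one$. By (\ref{lip}), applied to nested configurations,
\[
|\bar f(\sigma)-\bar f(\sigma')|\le(1+2\beta)\big(2|\ip\sigma\one-\ip{\sigma'}\one|\big)^{1/2}.
\]
For $u>0$, Markov's inequality gives
\[
G_g\big(\pm(\ip\sigma\one-M_0)\ge u\big)\le e^{-Nu^2\mp NuM_0}Z_{h\pm u}/Z_h .
\]
By (\ref{field}) and concentration, this is at most $e^{-Nu^2/4}$ outside an event of exponentially small probability. So $f(g,\sigma)$ is exponentially concentrated around its mean, uniformly in $f$. By Theorem \ref{T1} a), this mean is $\E f(\hg,\hs)+o(1)$.

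b) Let $\hat v^l$ be the iterates started from $(\hg,\hs)$, and fix $\delta$. Call a vector \emph{regular} if its $\|\cdot\|$-distance from a vector of i.i.d.\ square integrable functions of the site variables tends to $0$ in probability. Then $\hs$ and the $\phi^{(k)},\xi^{(k)}$ are regular, and Lipschitz functions of regular vectors are regular.

We continue the conditioning of Lemma \ref{Ldec} beyond step $K$, with $\hs$ revealed. Suppose that $\hat v^l$ is regular, and is determined by the revealed variables up to an error tending to $0$. Consider its component orthogonal to the directions used so far. If the norm of this component has a positive limit, use it as the next direction $\phi$, and add the resulting Gaussian vector $\xi$ to the site variables. Otherwise the component is negligible. In both cases, Lemma \ref{Ldec} b) shows that $\hg\hat v^l$ is regular and determined by the revealed variables in the same sense. By induction, the empirical distribution of $(\hat v^0,\dots,\hat v^l)$ converges to a nonrandom law $\nu_\delta$.

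If $g$ and $\hg$ have operator norms at most $3$, then $\|v^l-\hat v^l\|\le C_l(|g-\hg|+\|\sigma-\hs\|)$, with $C_l$ independent of $\delta$. By Theorem \ref{T1} a), the $\nu_\delta$ are therefore Cauchy as $\delta\to0$, and their limit has the stated property.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
Since $N^{-1}D(P_{\beta,h}\|P_{\beta,0})\le2h$, the first claim of a) follows from Proposition \ref{Prig} in zero field.

Let $e_N^*=\frac12\E\max_\sigma\ip\sigma{g\sigma}$. For $h>0$, Lemma \ref{Len} shows $e\le\liminf_Ne_N^*$. Next, $\beta^2(1-q)^2\le EC_q^2\le1$ and $s(a)\le\sqrt{1-a^2}$, so $Es(M_q)\le\sqrt{1-q}\le\beta^{-1/2}$. By the symmetry $\sigma\to-\sigma$, we have $Z_0\le Z_h$. Lemma \ref{Lid} now gives, on letting $h\to0$,
\[
\limsup_{N\to\infty}\Big(\frac1N\E\log Z_0-\beta e_N^*\Big)\le\beta^{-1/2}.
\]
So if $g$ is a GOE matrix and $\sigma\in A_\varepsilon(g)$ under $Q$, then, relative to $P_{\beta,0}$,
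\begin{equation}\label{gs}
\limsup_{N\to\infty}\Delta(Q)\le\beta^{-1/2}+\beta\varepsilon .
\end{equation}

The laws $P_{\beta,0}$ and $P_\infty$ are invariant under the gauge transformations $(g_{ij},\sigma_i)\to(\tau_i\tau_jg_{ij},\tau_i\sigma_i)$, $\tau\in\Sigma_N$. So $\sigma$ is uniform under both. The last claim of Proposition \ref{Prig} and (\ref{gs}) with $\varepsilon=0$ complete the proof of a).

For b), choose $\sigma\in A_\varepsilon(g)$ maximizing $f$, and apply an independent uniform gauge transformation to the pair. This makes $\sigma$ uniform, and changes neither $f$, nor the energy, nor the law of $g$. Take $\beta=\varepsilon^{-2/3}$. By (\ref{gs}) and Proposition \ref{Prig}, the expected maximum is asymptotically within $2\sqrt2\,\varepsilon^{1/6}$ of the mean of $f$ under $P_{\beta,0}$. The same holds for the minimum.
\end{proof}

\appendix
\section{Appendix}

The following is a standard application of the Guerra--Talagrand bound.

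\begin{lemma}\label{Lapp}
Let $h>0$. For $\varepsilon>0$ there is $c=c(\varepsilon)>0$ with the following properties, where $A=\{(\tau,\tau'):\ip\tau{\tau'}\ge q+\varepsilon\}$.
\begin{enumerate}
\item[a)] $G_g^{\otimes2}(A)\le e^{-cN}$ with probability tending to $1$.
\item[b)] If $\nu=\nu_N$ are random measures with $\limsup_NN^{-1}\E D(\nu\|G_g)\le\alpha$, then
\[
\limsup_N\E\nu^{\otimes2}(A)\le2\alpha/c.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
a) Let $u\ge0$ be a possible value of the overlap. Let $Z^{(2)}(u)$ be the partition function of two replicas constrained by $\ip\tau{\tau'}=u$. We use the Guerra--Talagrand bound \cite{Ta,Ch} with Lagrange multiplier $0$, and with fields which are identical for the two replicas up to time $u$ and independent afterwards. It states that
\[
\frac1N\E\log Z^{(2)}(u)\le2\Pa(\tilde x,h),
\]
whenever the function equal to $\tilde x/2$ on $[0,u)$ and to $\tilde x$ on $[u,1]$ is nondecreasing with values in $[0,1]$. Here $\Pa(\tilde x,h)$ is defined as in Section \ref{S2}, although $\tilde x$ need not be monotone.

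For $u>q$ and $0\le\lambda\le1$, the choice $\tilde x=x+\lambda1_{[q,u)}$ is admissible. The difference quotient of $\Phi$ in $\lambda$ solves a linear equation, and its Feynman--Kac representation (as in the proof of \cite[Lemma 2.2]{Lo}) gives
\[
\frac d{d\lambda}\Pa(\tilde x,h)\Big|_{\lambda=0+}=\frac{\beta^2}2\int_q^u(\psi(t)-t)\,dt .
\]
This is negative by Lemma \ref{Lpsi} a). By continuity in $u$ and compactness, there is $c>0$ such that $\inf_\lambda\Pa(\tilde x,h)\le\Pa-c$ for all $u\in[q+\varepsilon,1]$. Gaussian concentration and a union bound over the at most $N+1$ values of $u$ prove a).

b) On the event in a), the entropy inequality gives $cN\,\nu^{\otimes2}(A)\le2D(\nu\|G_g)+\log2$.
\end{proof}

\end{document}
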